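\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\epsi{\varepsilon}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem*{Con}{Condition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\begin{document}
\title[Diffusive Upper Bounds for a Crystal with Impurities]{Diffusive Upper Bounds for the Schr\"odinger Equation with a Periodic Potential and Random Impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $H=-\Delta+V(x)+W(\epsi x)+\omega_x$ on $\ell^2(\Z^d)$, with $V$ periodic and the $\omega_x$ independent with density $\rho$. We bound the mean square displacement for all times, in every dimension and at every strength of the disorder. The bound is $Ct$ if $\rho$ has Cauchy or heavier tails. It is $C_\delta t^{1+\delta}$, for every $\delta>0$, for a class of smooth positive densities containing the Gaussians, and $Ct^2/\sqrt{\log t}$ for bounded densities of compact support. For Cauchy disorder the averaged Kubo conductivity never exceeds its Drude value. In all three cases the semiclassical limit of the position operator is constant in time.
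\end{abstract}
\maketitle

\section{Introduction}

In the semiclassical theory of solids an electron in the $n$-th Bloch band is a classical particle obeying
\begin{equation}\label{sc}
\dot r=\nabla E_n(k),\qquad \dot k=-\nabla W(r).
\end{equation}
H\"overmann, Spohn, and Teufel \cite{HST} derived \eqref{sc} for an ideal crystal, as the limit of the rescaled position operator. Magnetic fields and first order corrections were added in \cite{PST}. Without a force the velocity in \eqref{sc} is constant, so an ideal crystal has no resistance. Textbooks complete the theory by letting the electron collide with impurities after a mean time $\tau$ \cite{AshM}. The motion is then diffusive, with the Drude constant
\begin{equation}\label{drude}
D=\tau\,\overline{v^2},\qquad \overline{v^2}=\text{average of $|\nabla E_n(k)|^2$ over $n$ and $k$},
\end{equation}
and the conductivity is finite.

We ask how much of this second half of the theory follows from the Schr\"odinger equation when the impurities are kept fixed and time tends to infinity. We work in the tight binding approximation,
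\begin{equation}\label{H}
H=-\Delta+V(x)+W(\epsi x)+\omega_x\quad\text{on }\ell^2(\Z^d),
\end{equation}
with independent, identically distributed $\omega_x$. For $V=W=0$ this is the Anderson model. Let $X$ denote the position operator. One has the ballistic bound $\|Xe^{-itH}\delta_0\|^2\le 2dt^2$, and for a periodic operator the order $t^2$ is attained \cite{Sp96,AK,Fi}. With disorder one expects at most linear growth. To prove linear growth for $d\ge3$ and weak disorder is the third problem on Simon's list \cite{Si00}.

Three lines of work bear on the question. The first lets the coupling $\lambda$ of the disorder tend to zero. It gives the linear Boltzmann equation at times $\lambda^{-2}$ \cite{Sp77,EY} and diffusion up to times $\lambda^{-2-\kappa}$, for some $\kappa>0$ \cite{ESY,BDH}. It gives no information at fixed $\lambda$ as $t\to\infty$.

The second is localization \cite{FS,AM}, which covers large disorder and extreme energies. Pure point spectrum also excludes ballistic motion \cite{Si90}. These results cannot reach a conducting phase.

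The third adds a time dependent noise, which destroys phase coherence. Diffusion can then be proved for all times \cite{KS,FSch}, but the bounds depend on the noise. For static disorder and $d\ge2$ we know of no earlier bound, valid for all times and outside the localized regime, that improves on $t^2$.

We prove such bounds, with the diffusive exponent for two large classes of distributions. Following B\"uttiker \cite{Bu} and D'Amato and Pastawski \cite{DP}, we attach an absorbing probe to every site, so that the potential becomes complex. The conductance of this network turns out to be \emph{superharmonic} in the potential at each single site. The Cauchy distribution is a harmonic measure, a fact Lloyd \cite{Ll} used to compute the averaged Green function. Averaging over it can therefore only lower the conductance below that of a clean crystal with absorption. The one-site identity behind this is a form of the equivalence between phase averaging and a single-channel probe, which is known in mesoscopic physics \cite{PSFB}. Our observation is that its error term has a sign, so that it can be iterated over all sites. Further arguments then remove the special distribution.

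Section \ref{s2} introduces the conductances. The results are stated in Section \ref{s3}, and Section \ref{s4} draws the consequences for \eqref{sc} and \eqref{drude}. The proofs occupy Sections \ref{s5} to \ref{s8}. Section \ref{s9} describes what we could not prove.

\section{Random Schr\"odinger operators}\label{s2}

Let $(\Delta\psi)(x)=\sum_{y\sim x}\psi(y)$, the sum running over nearest neighbors, and let
\[
H=-\Delta+U(x)+\omega_x .
\]
Here $U$ is an arbitrary bounded real function, for instance $V(x)+W(\epsi x)$. The $\omega_x$ are independent with a common density $\rho$, which satisfies one of the following conditions.

\begin{Con}[$\mathrm{C_{heavy}}$]
$\rho$ is lower semicontinuous and $\rho(\omega)\ge c(1+\omega^2)^{-1}$ for some $c>0$.
\end{Con}
\begin{Con}[$\mathrm{C_{smooth}}$]
$\rho\in C^2(\R)$, $\rho>0$, and $|\rho^{(j)}(\omega)|\le C_0(1+|\omega|)^{-2-j}$ for $j=0,1,2$.
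\end{Con}
\begin{Con}[$\mathrm{C_{comp}}$]
$\rho$ is bounded and has compact support.
\end{Con}

Typical examples are, respectively, the Cauchy density $\lambda/\pi(\omega^2+\lambda^2)$, a Gaussian, and the uniform density. Any piecewise continuous density satisfies $(\mathrm{C_{heavy}})$ after an arbitrarily small admixture of a Cauchy density. Each condition is invariant under $\omega\mapsto\lambda\omega$, so the disorder may be as weak as one likes.

With $B_L=[-L,L]^d\cap\Z^d$, the mean square displacement is
\[
m_L(t)=\frac1{|B_L|}\sum_{x\in B_L}\E\,\|(X-x)e^{-itH}\delta_x\|^2 .
\]
If $U$ is periodic, $m_L(t)$ converges as $L\to\infty$ to the average $m(t)$ over a unit cell.

The proofs take place in a finite box $\Lambda$. Let $H_0$ and $H_\Lambda$ be the restrictions of $-\Delta+U$ and $H$ to $\Lambda$. For a complex potential $\zeta_x=\omega_x-i\Gamma_x$ with $\Gamma_x>0$, and for $E\in\R$, put
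\[
G=(H_0+\zeta-E)^{-1}.
\]
This matrix is symmetric, and $\im G=G\Gamma G^*=G^*\Gamma G$. We will use
\begin{equation}\label{ward}
\im G_{xx}=\sum_y\Gamma_y|G_{xy}|^2,\qquad \int\im G_{xx}\,dE=\pi,\qquad \|\Gamma^{1/2}G\Gamma^{1/2}\|\le1 .
\end{equation}
The second relation holds because $G_{xx}$ is a Herglotz function of $E$ that behaves as $-1/E$ at infinity. The third holds because $\Gamma^{1/2}G\Gamma^{1/2}=(A-i)^{-1}$ with $A$ self-adjoint.

For $\varphi:\Lambda\to\R$ we define the \emph{conductance form}
\begin{equation}\label{cE}
\cE_\varphi(\zeta)=\sum_{x,y\in\Lambda}(\varphi_x-\varphi_y)^2\,\Gamma_x\Gamma_y|G_{xy}|^2 .
\end{equation}
Up to a constant, it is the power dissipated when probe $x$ is held at voltage $\varphi_x$. For $\varphi=X_1$ and constant $\Gamma=\eta$, the number $\cE_\varphi/\pi|\Lambda|$ is the regularized Kubo conductivity at Fermi energy $E$, cf.\ \cite{AG}.

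Let $\|\nabla\varphi\|^2$ be the sum of $(\varphi_x-\varphi_y)^2$ over the bonds of $\Lambda$, and let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. The matrix $J=[H_0,\varphi]$ is real and antisymmetric, with $\|J\|_2^2=2\|\nabla\varphi\|^2$. Since $[\varphi,G]=GJG$,
\begin{equation}\label{KG}
\cE_\varphi=\|\Gamma^{1/2}GJG\Gamma^{1/2}\|_2^2=\operatorname{tr}\big(J^*\,\im G\;J\,\im G\big).
\end{equation}

\begin{Lem}\label{basic}
Let $\omega$ be any real potential on $\Lambda$ and let $\eta,t>0$. Then
\begin{gather}
\frac1\pi\int\cE_\varphi(\omega-i\eta)\,dE=2\eta^2\int_0^\infty e^{-2\eta s}\|[\varphi,e^{-isH_\Lambda}]\|_2^2\,ds\le\frac{\|\nabla\varphi\|^2}{\eta},\label{abel}\\
\|[\varphi,e^{-itH_\Lambda}]\|_2^2\le\frac{4t}{\pi}\int\cE_\varphi(\omega-i/t)\,dE .\label{time}
\end{gather}
If $\eta\le\Gamma_x\le K\eta$ for all $x$, then
\begin{equation}\label{comp}
K^{-2}\cE_\varphi(\omega-i\eta)\le\cE_\varphi(\omega-i\Gamma)\le K^2\cE_\varphi(\omega-i\eta).
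\end{equation}
\end{Lem}
\begin{proof}
Use a real orthonormal eigenbasis $u_j$ of $H_\Lambda$ with eigenvalues $e_j$. Put $\nu_{jk}=e_j-e_k$ and $G_j=(e_j-E-i\eta)^{-1}$. Then
\begin{equation}\label{lor}
\int|G_jG_k|^2\,dE=\frac{2\pi}{\eta(\nu_{jk}^2+4\eta^2)},\qquad
\|[\varphi,e^{-itH_\Lambda}]\|_2^2=\sum_{j,k}J_{jk}^2\,\frac{4\sin^2(\nu_{jk}t/2)}{\nu_{jk}^2}.
\end{equation}
Both sides of the identity in \eqref{abel} equal $\sum 2\eta J_{jk}^2/(\nu_{jk}^2+4\eta^2)$, which is at most $\|J\|_2^2/2\eta$. Inequality \eqref{time} follows from $\min(t^2,4\nu^{-2})\le8/(\nu^2+4t^{-2})$.

Finally, $(\im G)^{-1}=\Gamma+(H_\Lambda-E)\Gamma^{-1}(H_\Lambda-E)$. Replacing $\Gamma$ by $\eta$ changes this positive matrix, and hence $\im G$, by at most a factor $K$ in the sense of forms. The last expression in \eqref{KG} is monotone in each factor $\im G$, which gives \eqref{comp}.
\end{proof}

\begin{Lem}\label{vol}
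If $L\ge20dt$ and $\Lambda=B_{2L}$, then
\[
m_L(t)\le C+\frac C{|\Lambda|}\sum_{i=1}^d\E\,\|[X_i,e^{-itH_\Lambda}]\|_2^2
\]
with $C=C(d)$. If $U$ is periodic, then $|\Lambda|^{-1}\sum_i\E\|[X_i,e^{-itH_\Lambda}]\|_2^2$ converges to $m(t)$ as the cube $\Lambda$ increases to $\Z^d$.
\end{Lem}
\begin{proof}
Expand $e^{-itH}\delta_x$ in a Dyson series in $\Delta$. The $n$-th term has norm at most $(2dt)^n/n!$ and is supported within distance $n$ of $x$. It is the same for $H$ and $H_\Lambda$ if $n\le\ell$, where $\ell$ is the distance from $x$ to the boundary. Hence
\[
\|(X-x)(e^{-itH}-e^{-itH_\Lambda})\delta_x\|\le2\sum_{n>\ell}n(2dt)^n/n! ,
\]
and both claims follow.
\end{proof}

\section{Main results}\label{s3}

\begin{The}\label{T1}
Let $d\ge1$ and $\delta>0$, and set
\[
b(t)=\begin{cases}t&\text{under }(\mathrm{C_{heavy}}),\\ t^{1+\delta}&\text{under }(\mathrm{C_{smooth}}),\\ t^2(\log t)^{-1/2}&\text{under }(\mathrm{C_{comp}}).\end{cases}
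\]
Then $m_L(t)\le C\,b(t)$ for all $t\ge2$ and $L\ge20dt$. The constant depends only on $d$, $\rho$, $\delta$ and, in the last case, on $\sup|U|$. In particular, for periodic $U$ and all $t\ge2$,
\[
\E\,\|Xe^{-itH}\delta_0\|^2\le C'\,b(t).
\]
\end{The}

The starting point of the proof is an exact inequality without constants.

\begin{The}\label{T2}
Let $c_x$ be independent standard Cauchy variables and let $\lambda_x\ge0$. For every $\Lambda$, $U$, $E$, $\varphi$ and every complex potential $\zeta$ with $\im\zeta_x<0$,
\[
\E\,\cE_\varphi(\zeta+\lambda c)\le\cE_\varphi(\zeta-i\lambda).
\]
\end{The}

Take $\zeta=-i\eta$ and $\lambda$ constant. Then the theorem says that the averaged Kubo conductivity of the Lloyd model is at most that of the clean system with $\eta$ replaced by $\eta+\lambda$. This holds at every Fermi energy, in every box and for every $\eta>0$.

For general densities put
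\[
\cD_\varphi(\eta)=\E\int\cE_\varphi(\omega-i\eta)\,dE .
\]

\begin{The}\label{T3}
The following bounds hold for every box $\Lambda$ and $0<\eta\le\frac12$, with constants as in Theorem \ref{T1}.
\begin{enumerate}
\item[(i)] Under $(\mathrm{C_{heavy}})$, $\cD_\varphi(\eta)\le C\|\nabla\varphi\|^2$. Moreover $\E\,\cE_\varphi(\omega-i\eta)\le C\|\nabla\varphi\|^2$ for every $E$.
\item[(ii)] Under $(\mathrm{C_{smooth}})$, $\cD_\varphi(\eta)\le C\eta^{-\delta}\|\nabla\varphi\|^2$.
\item[(iii)] Under $(\mathrm{C_{comp}})$, $\cD_{X_i}(\eta)\le C|\Lambda|\,\eta^{-1}|\log\eta|^{-1/2}$.
\end{enumerate}
\end{The}

Since $\|\nabla X_i\|^2\le|\Lambda|$, Theorem \ref{T1} follows from Theorem \ref{T3}, inequality \eqref{time} and Lemma \ref{vol}. The second assertion in (i) says that the dc conductivity is bounded, uniformly in the Fermi energy.

In (i) the quantum conductance form is dominated by the Dirichlet form of a random walk. In the plane that walk is recurrent, and this has a spectral consequence.

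\begin{The}\label{T4}
Let $d\le2$ and assume $(\mathrm{C_{heavy}})$. Then, for every $U$, almost surely $H$ has no absolutely continuous spectrum.
\end{The}

\section{The semiclassical limit and the Drude formula}\label{s4}

Let $H$ be as in \eqref{H}, with $V$ and $W$ bounded. As in \cite{HST}, the macroscopic position operator is
\[
x^\epsi(t)=\epsi\,e^{itH/\epsi}Xe^{-itH/\epsi}.
\]
For $\psi$ of finite support, let $\psi^\epsi_r=\psi(\cdot-\lfloor r/\epsi\rfloor)$ be the same state placed at the macroscopic point $r$. In the ideal crystal $x^\epsi(t)$ follows the flow \eqref{sc}. With impurities it does not move.

\begin{Cor}
Assume one of the three conditions on $\rho$. For all $t,R>0$ and small $\epsi$,
\[
\int_{|r|\le R}\E\,\|(x^\epsi(t)-r)\psi_r^\epsi\|^2\,dr\le C\epsi^2\,b(t/\epsi).
\]
The right side tends to zero (take $\delta<1$), and under $(\mathrm{C_{heavy}})$ it is $O(\epsi)$.
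\end{Cor}
\begin{proof}
Expand $\psi$ in the vectors $\delta_y$. The left side is at most $C\epsi^2(1+m_L(t/\epsi))$, where $L$ is an integer of size $(R+20dt+1)/\epsi$. The constant in Theorem \ref{T1} is uniform in $\epsi$.
\end{proof}

Next let $W=0$, let $V$ be periodic, and let $\rho$ be Cauchy of width $\lambda$. Write $m_\lambda$ for $m$ and define
\[
D_\lambda(\eta)=2\eta^2\int_0^\infty e^{-2\eta t}m_\lambda(t)\,dt ,
\]
so that $m_\lambda(t)=2Dt$ would give $D_\lambda(\eta)=D$. In the ideal crystal $m_0(t)/t^2\to\overline{v^2}$ \cite{AK,Fi}. The averaged amplitude $\E\,e^{-itH}$ decays as $e^{-\lambda t}$ \cite{Ll}, so the collision time is $\tau=1/2\lambda$.

\begin{Cor}
For all $\lambda,\eta,t>0$,
\[
D_\lambda(\eta)\le D_0(\eta+\lambda),\qquad m_\lambda(t)\le\frac{4d\,t^2}{1+\lambda t}.
\]
As $\lambda\to0$, $\ \sup_{\eta>0}D_\lambda(\eta)\le\tau\,(\overline{v^2}+o(1))$.
\end{Cor}
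\begin{proof}
Integrate Theorem \ref{T2} over $E$, use \eqref{abel} and \eqref{time}, and pass to infinite volume by Lemma \ref{vol} and dominated convergence. For the last claim, note that $2\gamma D_0(\gamma)$ is bounded by $2d$ and tends to $\overline{v^2}$ as $\gamma\to0$. Now treat the cases $\eta+\lambda\le\sqrt\lambda$ and $\eta+\lambda>\sqrt\lambda$ separately.
\end{proof}

Thus, at weak disorder, the textbook formula \eqref{drude} is an upper bound on all time scales.

\section{Dependence on a single impurity}\label{s5}

Fix $x\in\Lambda$ and let $G'$ be the Green function of $\Lambda\setminus\{x\}$, extended by zero. Let $\mathsf n=\sum_{y\sim x}\delta_y$. The Schur complement formula reads
\begin{equation}\label{schur}
G=G'+g\,ww^T,\qquad g=G_{xx}=\frac1{\zeta_x-\Sigma_x},\qquad w=\delta_x+G'\mathsf n ,
\end{equation}
where $\Sigma_x=E-U(x)+\mathsf n^TG'\mathsf n$. None of $G'$, $w$, $\Sigma_x$ depends on $\zeta_x$. For $y\ne x$ put $p_y=\Gamma_y|w_y|^2$. Then $\im\Sigma_x=\sum_{y\neq x}p_y$. Define
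\[
Q_x=\sum_{y\ne x}(\varphi_y-\varphi_x)^2p_y,\qquad \mu_x=\sum_{y\ne x}(\varphi_y-\varphi_x)\,p_y .
\]
Writing $g_x=G_{xx}$, we have
\begin{equation}\label{sumQ}
\cE_\varphi=\sum_x\Gamma_x|g_x|^2Q_x .
\end{equation}

\begin{Lem}\label{key}
There are $\cE'\in\R$ and $\kappa_x\in\mathbb C$, independent of $\zeta_x$, such that $|\kappa_x|\le5Q_x$ and
\begin{equation}\label{keyeq}
\cE_\varphi(\zeta)=\cE'+2\re(\kappa_x\,g)-2\mu_x^2\,|g|^2 .
\end{equation}
In particular $\cE_\varphi$ is superharmonic in $\zeta_x$.
\end{Lem}
\begin{proof}
We may assume $\varphi_x=0$. Insert \eqref{schur} into \eqref{cE}. The pairs $y,y'\ne x$ contribute
\[
\cE'+2\re(\kappa'g)+|g|^2\sum_{y,y'\ne x}(\varphi_y-\varphi_{y'})^2p_yp_{y'} ,
\]
where $\cE'$ is the conductance form of $G'$ and
\[
\kappa'=\sum_{y,y'\ne x}(\varphi_y-\varphi_{y'})^2\,\Gamma_y\Gamma_{y'}\overline{G'_{yy'}}\,w_yw_{y'} .
\]
The double sum over $p_yp_{y'}$ equals $2Q_x\im\Sigma_x-2\mu_x^2$. The pairs containing $x$ contribute $2\Gamma_x|g|^2Q_x$. Since $|g|^2(\Gamma_x+\im\Sigma_x)=\im g$, we obtain \eqref{keyeq} with $\kappa_x=\kappa'-iQ_x$.

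It remains to bound $\kappa'$. We have $\overline{G'}\,\Gamma w=(\im G')\mathsf n=\im w$, so
\[
\kappa'=2\sum_y\varphi_y^2\,\Gamma_yw_y\im w_y-2(\varphi\Gamma w)^T\,\overline{G'}\,(\varphi\Gamma w).
\]
The first term is at most $2Q_x$ in modulus. So is the second, by the last bound in \eqref{ward}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
As a function of $\zeta_x$, $g$ is holomorphic in the lower half plane and bounded at positive distance from the real axis. By Poisson's formula,
\[
\E\,g(\zeta_x+\lambda_xc_x)=g(\zeta_x-i\lambda_x).
\]
Also $\E|g|^2\ge|\E g|^2$. By \eqref{keyeq}, the average of $\cE_\varphi$ over $c_x$ is therefore at most its value at $\zeta_x-i\lambda_x$. This holds whatever the other potentials are, so we can treat the sites one after the other.
\end{proof}

\section{Heavy tails}\label{s6}

Under $(\mathrm{C_{heavy}})$ most sites carry a hidden Cauchy variable. We turn these sites into absorbers and then use a Combes--Thomas estimate \cite{CT} in a random metric.

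\begin{proof}[Proof of Theorem \ref{T3}(i)]
Let $p=(8d)^{-4}$ and let $P_h$ be the Cauchy density of width $h$. By lower semicontinuity there is $\rho_1\in C_c(\R)$ with $0\le\rho_1\le\rho$ and $\int\rho_1\ge1-p/2$. As $h\to0$,
\[
\sup_\omega\,(1+\omega^2)\,|P_h*\rho_1-\rho_1|\to0 .
\]
By the lower bound on $\rho$ we can thus fix $h\in(0,1]$ with $(1-p/2)P_h*\rho_1\le\rho$. Consequently we may represent
\[
\omega_x=\omega_x'+h\,s_xc_x,\qquad s_x\in\{0,1\},\qquad \mathbb P(s_x=0)\le p .
\]
Here the pairs $(\omega'_x,s_x)$ are independent, and independent of the standard Cauchy variables $c_x$. Theorem \ref{T2} gives
\[
\E\,\cE_\varphi(\omega-i\eta)\le\E\,\cE_\varphi(\omega'-i\Gamma),\qquad\Gamma_x=\eta+hs_x\le2 .
\]

Call a bond \emph{absorbing} if $s=1$ at both of its ends. Let $\mathsf d(x,y)$ be the least number of absorbing bonds on a path from $x$ to $y$ in $\Z^d$. Define $\alpha>0$ by $4d\sinh\alpha=h$. Fix $x$, and put $\theta_y=\alpha\,\mathsf d(x,y)$ and $f=G\delta_x$, with $G$ the Green function of $\omega'-i\Gamma$. Take the scalar product of $G^{-1}f=\delta_x$ with $e^{2\theta}f$. Its imaginary part gives
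\[
\sum_ye^{2\theta_y}\Gamma_y|f_y|^2\le\im G_{xx}+\sum_{\text{bonds }\{y,y'\}}|e^{2\theta_y}-e^{2\theta_{y'}}|\,|f_y||f_{y'}| .
\]
Only absorbing bonds contribute to the last sum. It is therefore at most
\[
2d\sinh\alpha\sum_{y:\,s_y=1}e^{2\theta_y}|f_y|^2,
\]
and this is at most half of the left side. Hence
\begin{equation}\label{agmon}
\cE_\varphi(\omega'-i\Gamma)\le2\sum_{x,y}(\varphi_x-\varphi_y)^2\,e^{-2\alpha\mathsf d(x,y)}\,\Gamma_x\im G_{xx}.
\end{equation}
By \eqref{ward}, $\Gamma_x\im G_{xx}$ is at most $1$, and its integral over $E$ is at most $2\pi$.

Let $n=|x-y|_1$ and suppose $\mathsf d(x,y)\le n/2$. Then some self-avoiding path of $n$ steps from $x$ has at least $n/2$ non-absorbing bonds, and so at least $n/4$ sites with $s=0$. The probability of this is at most $(2d)^n2^{n+1}p^{n/4}=2^{1-n}$. Therefore
\[
\E\,e^{-2\alpha\mathsf d(x,y)}\le e^{-\alpha n}+2^{1-n}.
\]
Finally join $x$ to $y$ by a coordinate path in $\Lambda$ and apply the Schwarz inequality along it. This gives $\sum_{x,y}e^{-a|x-y|_1}(\varphi_x-\varphi_y)^2\le C_a\|\nabla\varphi\|^2$ for every $a>0$. Both assertions now follow from \eqref{agmon}.
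\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The preceding proof applies unchanged if $\omega_0$ is replaced by the fixed value $-i$, with the origin counted as a site with $s_0=1$. Let $\varphi$ have finite support $S$ and $\varphi_0=1$. Keeping only the pairs $(0,y)$ in \eqref{cE}, we get
\begin{equation}\label{escape}
\E\int\sum_{y\notin S}\eta\,|G_{0y}|^2\,dE\le C\|\nabla\varphi\|^2 .
\end{equation}
By strong resolvent convergence and Fatou's lemma this holds also for $\Lambda=\Z^d$.

For $z=E+i\eta$ put $r_y=\langle\delta_0,(H-z)^{-1}\delta_y\rangle$, $w_y=r_y/r_0$ and $\beta=\omega_0-1/r_0$. Then $G_{0y}=-w_y/(\beta+i)$ and $\eta\|w\|^2=\im\beta$. So the integrand in \eqref{escape} equals
\[
\frac{\im\beta-\eta\sum_{y\in S}|w_y|^2}{|\beta+i|^2}.
\]
For almost every $E$ the $r_y$ have finite limits as $\eta\to0$, and the limit of $r_0$ is not zero. Fatou's lemma gives
\[
\E\int\frac{\im\beta(E+i0)}{|\beta(E+i0)+i|^2}\,dE\le C\|\nabla\varphi\|^2 .
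\]
For $d\le2$ and $\varphi_x=(1-\log(1+|x|)/\log n)_+$, the right side tends to zero as $n\to\infty$. Hence, almost surely, $\im r_0(E+i0)=0$ for almost every $E$, so the spectral measure of $\delta_0$ is singular. The same argument applies at every site.
\end{proof}

\section{Smooth densities}\label{s7}

A Gaussian does not dominate any Cauchy density, so we cannot move the potential into the complex plane in one step. Instead we increase the absorption continuously. Since $\partial g/\partial\Gamma_x=ig^2$, Lemma \ref{key} gives
\begin{equation}\label{deriv}
\frac{\partial\cE_\varphi}{\partial\Gamma_x}=2\re(i\kappa_xg^2)+4\mu_x^2|g|^2\im g\ \ge\ 2\re(i\kappa_xg^2).
\end{equation}
The last term would average to zero if $\omega_x$ were distributed by Lebesgue measure. We therefore put most of the absorption on a sparse set of sites whose potentials have an almost flat distribution.

Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. For $0<\alpha\le\frac12$ and $R\ge1$ set
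\[
q_\infty(\omega)=\re\,(1-i\omega)^{-\alpha},\qquad q(\omega)=q_\infty(\omega)\chi(\omega/R).
\]
Then $q\ge0$, and $q\ge\frac12$ on $[-1,1]$.

\begin{Lem}\label{flat}
There is a constant $C$, independent of $\alpha$ and $R$, such that for $\im\beta>0$
\begin{equation}\label{flat1}
\Big|\int\frac{q(\omega)\,d\omega}{(\omega-\beta)^2}\Big|\le C\alpha\int\frac{q(\omega)\,d\omega}{|\omega-\beta|^2}+CR^{-\alpha}\frac{R}{|\beta+iR|^2}.
\end{equation}
If $k\in C^2(\R)$ and $|k^{(j)}|\le C_1(1+|\omega|)^{-2-j}$ for $j\le2$, then
\begin{equation}\label{flat2}
\Big|\int\frac{k(\omega)\,d\omega}{(\omega-\beta)^2}\Big|\le\frac{CC_1}{|\beta+i|^2}.
\end{equation}
\end{Lem}
\begin{proof}
For any $k\in C^2\cap L^1$ and $r>0$,
\begin{equation}\label{cut}
\Big|\int\frac{k\,d\omega}{(\omega-\beta)^2}\Big|\le Cr^{-2}\|k\|_{L^1}+C\max_{j\le2}\,r^{j-1}\sup_{|\omega-\re\beta|\le r}|k^{(j)}| ,
\end{equation}
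and the second term can be dropped if $\im\beta\ge r$. To see this, scale to $r=1$ and cut off smoothly near $\re\beta$. In the inner part integrate by parts twice, which produces the locally integrable function $\log(\omega-\beta)$.

For \eqref{flat2} take $r=|\beta+i|/4$. If $\im\beta<r$, then $1+|\omega|\ge2r$ in the supremum, and the bound follows.

For \eqref{flat1} with $|\beta|\ge R/2$ take $r=|\beta|/4$. We have $\|q\|_{L^1}\le CR^{1-\alpha}$. If $\im\beta<r$, then $|\omega|\ge2r\ge R/4$ in the supremum. There $|q^{(j)}|\le CR^{-\alpha-j}$, and the supremum vanishes for $r>R$. So \eqref{cut} is bounded by the last term of \eqref{flat1}.

Now let $|\beta|\le R/2$ and $\Psi(\beta)=(1-i\beta)^{-\alpha}$. The formulas of Cauchy and Poisson give
\[
\int\frac{q_\infty\,d\omega}{(\omega-\beta)^2}=i\pi\Psi'(\beta),\qquad\int\frac{q_\infty\,d\omega}{|\omega-\beta|^2}=\frac{\pi\re\Psi(\beta)}{\im\beta}.
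\]
Moreover $|\Psi'|\le\alpha|\Psi|/\im\beta\le\sqrt2\,\alpha\re\Psi/\im\beta$. Replacing $q_\infty$ by $q$ changes each integral by at most $CR^{-1-\alpha}$. This proves \eqref{flat1}.
\end{proof}

Choose $p\in(0,1]$ so small that $\rho_1=pq\le\rho$, and put $\rho_0=\rho-\rho_1$. Attach a label $s_x\in\{0,1\}$ to each site, so that the pairs $(s_x,\omega_x)$ are independent with law $\rho_s(\omega)\,d\omega$. For $K\ge2$ and $\eta\le1/K$ let
\[
\Gamma_x=\eta K^{s_x}\le1 .
\]
In this section $G$, $\Sigma_x$ and $Q_x$ refer to $\zeta=\omega-i\Gamma$, and $\langle\cdot\rangle$ stands for $\E\int\cdot\ dE$. The last term of \eqref{flat1} leads to the quantity
\[
Z(R)=\sum_x\Big\langle\frac{R\,Q_x}{|\Sigma_x+iR|^2}\Big\rangle ,
\]
which measures the flux into a single absorber of strength $R$.

\begin{Lem}\label{Z}
$Z(R)\le C\,(Z(1)+\|\nabla\varphi\|^2)$, where $C$ depends only on $d$ and $C_0$.
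\end{Lem}
\begin{proof}
Fix $x$, and let $\mathcal N$ consist of $x$ and its neighbors in $\Lambda$. Let $G^R$ be the Green function with $\zeta_x$ replaced by $-iR$. By \eqref{schur} and \eqref{ward},
\begin{equation}\label{GR}
\frac{R\,Q_x}{|\Sigma_x+iR|^2}=\sum_v\Gamma_v(\varphi_v-\varphi_x)^2\,R|G^R_{xv}|^2,\qquad R|G^R_{xv}|^2\le\im G^R_{vv}.
\end{equation}
After integration over $E$, the terms with $v\in\mathcal N$ contribute at most $\pi\sum_{v\sim x}(\varphi_v-\varphi_x)^2$.

Let $v\notin\mathcal N$. Freeze $E$ and all variables outside $\mathcal N$, and write $\E_{\mathcal N}$ for the remaining average. Let $G^\circ$ be the Green function for a second, independent sample $\zeta^\circ$ of the variables in $\mathcal N$. Put $\ell=8C_0(2d+1)$ and consider the event
\[
\mathcal G=\{\,|\omega^\circ_y|\le\ell\ \text{ and }\ |G^\circ_{yy}|\le\ell\ \text{ for all }y\in\mathcal N\,\}.
\]
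Each of these conditions fails with probability at most $2C_0/\ell$. For the second kind this is because failure requires $|\omega_y^\circ-\re\Sigma^\circ_y|<1/\ell$. Hence $\mathcal G$ has probability at least $\frac12$. On $\mathcal G$, for $y\in\mathcal N$,
\begin{equation}\label{nonres}
|G^\circ_{yy}|\,|\Sigma_y^\circ+i|=|G^\circ_{yy}(\zeta_y^\circ+i)-1|\le C .
\end{equation}

Fix $\zeta^\circ\in\mathcal G$, and put $f=G^\circ\delta_v$ and $\tilde f=f-f_x\delta_x$. Then $(G^R)^{-1}\tilde f=\delta_v+a$, where $a$ is supported in $\mathcal N$ and
\[
a_x=-\sum_{y\sim x}f_y,\qquad a_y=(\zeta_y-\zeta_y^\circ)f_y+f_x\quad(y\sim x).
\]
Since $\tilde f_x=0$, we get $G^R_{xv}=-\sum_{y\in\mathcal N}G^R_{xy}a_y$. Now $R|G^R_{xx}|^2\le1$. For $y\sim x$ we use \eqref{GR}, integrate over $(s_y,\omega_y)$ first, and recall that $(1+\omega^2)\rho_s\le C_0$. This gives
\[
\E_{\mathcal N}\,(1+\omega_y^2)\,R|G^R_{xy}|^2\le\E_{\mathcal N}\,(1+\omega_y^2)\im G^R_{yy}\le2\pi C_0 .
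\]
It follows that
\[
\E_{\mathcal N}\,R|G^R_{xv}|^2\le C\sum_{y\in\mathcal N}|G^\circ_{yv}|^2 .
\]
Multiply by $\Gamma_v(\varphi_v-\varphi_x)^2$, sum over $v\notin\mathcal N$, and use
\[
(\varphi_v-\varphi_x)^2\le2(\varphi_v-\varphi_y)^2+2(\varphi_y-\varphi_x)^2 .
\]
By \eqref{ward} and \eqref{nonres}, the result is at most
\[
C\sum_{y\in\mathcal N}\Big(\frac{Q_y^\circ}{|\Sigma^\circ_y+i|^2}+(\varphi_y-\varphi_x)^2\im G^\circ_{yy}\Big).
\]
Average this over $\zeta^\circ\in\mathcal G$, and then drop the restriction to $\mathcal G$ at the cost of a factor $2$. Finally integrate over $E$ and the frozen variables, and sum over $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
Let $\sigma(\eta)=\langle\cE_\varphi(\omega-i\Gamma)\rangle$ and $\beta_{x,s}=\Sigma_x+i\eta K^s$. By \eqref{sumQ},
\begin{equation}\label{main}
\sigma\ge\eta Kp\,A,\qquad A=\sum_x\Big\langle Q_x\int\frac{q(\omega)\,d\omega}{|\omega-\beta_{x,1}|^2}\Big\rangle .
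\end{equation}
For $|\omega|\le1$ we have $q\ge\frac12$ and $|\omega-\beta_{x,1}|^2\le8|\Sigma_x+i|^2$. Hence $Z(1)\le8A$.

We have $\mu_x^2\le Q_x\im\Sigma_x$ and $\im\Sigma_x\im g\le1$. So \eqref{deriv} and \eqref{sumQ} give $|\eta\partial_\eta\cE_\varphi|\le14\,\cE_\varphi$, which justifies differentiation under the integrals. The coefficient $\kappa_x$ does not depend on $(s_x,\omega_x)$. Averaging \eqref{deriv} over this pair first, we obtain
\[
-\eta\sigma'(\eta)\le10\sum_{s=0,1}\eta K^s\sum_x\Big\langle Q_x\,\Big|\int\frac{\rho_s(\omega)\,d\omega}{(\omega-\beta_{x,s})^2}\Big|\Big\rangle .
\]
By \eqref{flat2} the term $s=0$ is at most $C_{\alpha,R}\,\eta Z(1)$, with $C_{\alpha,R}$ independent of $K$. By \eqref{flat1} the term $s=1$ is at most $C\eta Kp\,(\alpha A+R^{-\alpha}Z(R))$. Lemma \ref{Z} and \eqref{main} now yield
\[
-\eta\sigma'\le\Big(C\alpha+CR^{-\alpha}+\frac{8C_{\alpha,R}}{Kp}\Big)\sigma+CK\eta\,\|\nabla\varphi\|^2 ,
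\]
where $C$ depends only on $d$ and $C_0$.

Choose first $\alpha$, then $R$ and $p$, and finally $K$, so that the bracket is at most $\delta$. Then $(\eta^\delta\sigma)'\ge-CK\eta^\delta\|\nabla\varphi\|^2$. By \eqref{abel} and \eqref{comp}, $\sigma(1/K)\le\pi K^3\|\nabla\varphi\|^2$. Integrating from $\eta$ to $1/K$ gives
\[
\sigma(\eta)\le C'\eta^{-\delta}\|\nabla\varphi\|^2 .
\]
By \eqref{comp}, $\cD_\varphi(\eta)\le K^2\sigma(\eta)$. For $\eta\ge1/K$ the claim follows from \eqref{abel}.
\end{proof}

\section{Compactly supported densities}\label{s8}

A single bounded impurity rotates the scattering phase only through an arc. This is still enough to exclude ballistic motion. If the motion were ballistic, the velocities in the remote past and in the remote future would agree. We show that this is incompatible with resampling one site. In one dimension this is the mechanism behind Kotani's theorem \cite{Ko}.

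\begin{proof}[Proof of Theorem \ref{T3}(iii)]
Write $X$ for $X_i$, and $x$ also for the corresponding coordinate of $x$. Let $J=[H_0,X]$, so that $\|J\|\le2$. Put $z=E+i\eta$ and $G=(H_\Lambda-z)^{-1}$. With the notation of the proof of Lemma \ref{basic}, define
\[
F=\sum_{j,k}J_{jk}^2|G_jG_k|^2,\qquad Y=\sum_{j,k}J_{jk}^2|G_jG_k|^2\frac{\nu_{jk}^2}{\nu_{jk}^2+4\eta^2},
\]
and
\[
M(\eta)=\frac1{|\Lambda|}\,\E\sum_{j,k}J_{jk}^2\frac{4\eta^2}{\nu_{jk}^2+4\eta^2}.
\]
The function $M$ is increasing, and \eqref{lor} gives
\begin{equation}\label{FM}
\E\int F\,dE=\frac{\pi|\Lambda|}{2\eta^3}M,\qquad\E\int Y\,dE=\frac{\pi|\Lambda|}{4\eta^3}\,\eta M' .
\end{equation}
Since $\cE_X=\eta^2F$, we have to show that $M(\eta)\le C|\log\eta|^{-1/2}$.

Let $\phi_x=(X-x)G\delta_x=GJG\delta_x$, so that $F=\sum_x\|\phi_x\|^2$. By \eqref{schur}, $G\delta_x=gw$. Decompose
\[
(X-x)w=a_xw+w^\perp,\qquad\langle w,w^\perp\rangle=0,\quad a_x\in\R .
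\]
The operator $S=(H_\Lambda-\bar z)G=1+2i\eta G$ is unitary, and $SG^*=G$. Put $\xi_x=S\,\overline{w^\perp}$. Because $w^T\overline{w^\perp}=0$, formula \eqref{schur} shows that \emph{$\xi_x$ does not depend on $\omega_x$}. We have
\begin{equation}\label{split}
\|\phi_x\|^2=a_x^2\|G\delta_x\|^2+|g|^2\|\xi_x\|^2,\qquad GJG^*\delta_x=S\bar\phi_x=a_xG\delta_x+\bar g\,\xi_x .
\end{equation}

\emph{Step 1: two quantities bounded by $Y$.} Since $|\im(G_j\bar G_k)|=\eta|\nu_{jk}||G_jG_k|^2$, this number is at most $|G_jG_k|\min(1,|\nu_{jk}|/\eta)$. Taking imaginary parts componentwise, we get
\begin{equation}\label{Y1}
\sum_x\|\im(GJG^*\delta_x)\|^2=\sum_{j,k}J_{jk}^2|\im(G_j\bar G_k)|^2\le5Y .
\end{equation}
Next, $A_{jk}=J_{jk}G_jG_k(\bar G_j-\bar G_k)$ is symmetric in $j$ and $k$. Therefore
\begin{align*}
a_x\|G\delta_x\|^2=\langle G\delta_x,\phi_x\rangle&=\frac12\sum_{j,k}u_j(x)u_k(x)A_{jk}\\
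&=\sum_{j,k}u_j(x)u_k(x)A_{jk}\frac{|G_j|^2}{|G_j|^2+|G_k|^2}.
\end{align*}
Apply the Schwarz inequality in $j$, using $\sum_ju_j(x)^2|G_j|^2=\|G\delta_x\|^2$, and then sum over $x$. This gives
\begin{equation}\label{Y2}
\sum_xa_x^2\|G\delta_x\|^2\le\sum_{j,k}\frac{|A_{jk}|^2}{|G_j|^2+|G_k|^2}
=\sum_{j,k}\frac{J_{jk}^2|G_jG_k|^2\,\nu_{jk}^2}{|e_j-z|^2+|e_k-z|^2}\le2Y .
\end{equation}
From \eqref{split}, \eqref{Y1} and \eqref{Y2} we obtain
\begin{equation}\label{Y3}
F\le2Y+\sum_x|g_x|^2\|\xi_x\|^2,\qquad\sum_x\|\im(\bar g_x\xi_x)\|^2\le14Y .
\end{equation}

\emph{Step 2: the phase of $g$ is random.} Let $\E_x$ be the average over $\omega_x$, and let $N_x=\E_x\im g$. Write $g=(\omega_x-\beta)^{-1}$, where $\im\beta=\eta\|w\|^2$. The angle $\theta=\arg g\in(0,\pi)$ satisfies
\[
|d\theta|=\im g\,d\omega_x=\im\beta\,|g|^2\,d\omega_x .
\]
So the measure $\im\beta\,|g|^2\rho\,d\omega_x$ has mass $N_x$, and as a measure in $\theta$ its density is at most $\|\rho\|_\infty$. Its integral against $\sin^2(\theta-\theta_0)$ is thus at least $cN_x^3$, for every $\theta_0$, with $c>0$ depending only on $\|\rho\|_\infty$. Applying this to each component of $\xi_x$ gives
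\[
\E_x\|\im(\bar g\xi_x)\|^2\ge cN_x^3\frac{\|\xi_x\|^2}{\im\beta},\qquad\text{whereas}\qquad\E_x|g|^2\|\xi_x\|^2=N_x\frac{\|\xi_x\|^2}{\im\beta}.
\]
From $\|\phi_x\|\le2\eta^{-1}\|G\delta_x\|$ we get $\|\xi_x\|^2/\im\beta\le4\eta^{-3}$. Distinguishing the cases $N_x>\vartheta$ and $N_x\le\vartheta$, we find for every $\vartheta>0$
\begin{equation}\label{dich}
\E_x|g|^2\|\xi_x\|^2\le\frac1{c\vartheta^2}\,\E_x\|\im(\bar g\xi_x)\|^2+4\eta^{-3}\min(N_x,\vartheta).
\end{equation}

\emph{Step 3: a differential inequality.} The operators $H_\Lambda$ are uniformly bounded, so $N_x\le4\eta/E^2$ for large $|E|$. Hence $\int\min(N_x,\vartheta)\,dE\le C(\vartheta+\eta)$. Combining \eqref{FM}, \eqref{Y3} and \eqref{dich}, we find a constant $C_1\ge1$ such that
\[
M\le C_1\big(\vartheta^{-2}\eta M'+\vartheta+\eta\big),\qquad0<\vartheta\le1 .
\]
As $M\le2$, we may take $\vartheta=M/4C_1$. We conclude that $M^3\le C\eta M'$ whenever $M(\eta)\ge4C_1\eta$.

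Fix $\eta_0\le\frac12$. If $M(\eta_0)\le4C_1\sqrt{\eta_0}$, there is nothing to prove. Otherwise, since $M$ is increasing, $-\eta\,(M^{-2})'\ge2/C$ on $[\eta_0,\sqrt{\eta_0}]$. Integration gives $M(\eta_0)^{-2}\ge|\log\eta_0|/C$.
\end{proof}

\section{Open problems}\label{s9}

For compactly supported densities, the uniform one included, we fall short of the diffusive bound. The argument of Section \ref{s7} needs impurities whose scattering phase runs through almost a full circle. A bounded impurity provides this only when it sits in a rare trapping configuration. We have not been able to control the coupling of such a trap to its surroundings. We also do not know how to remove the factor $t^\delta$ for Gaussian disorder.

All our estimates are upper bounds. No matching lower bound can hold under our hypotheses, since they include large disorder. For weak disorder and $d\ge3$, linear growth is expected, and the exponent in the first case of Theorem \ref{T1} would then be optimal. A lower bound requires an upper estimate on the term $\mu_x^2|g|^2$ in \eqref{keyeq}, which we simply discarded. Its sign is that of the weak localization correction \cite{AALR}.

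Finally, two features of the model were essential. The symmetry of $G$ makes this term a square, and with a magnetic field it becomes a product of two different factors. Each impurity is also a perturbation of rank one, which is no longer true for the continuum crystal of \cite{HST}.

\end{document}
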